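\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dee}{\partial}
\newcommand{\deebar}{\overline\partial}
\newcommand{\La}{\Lambda}
\newcommand{\one}{\mathbf 1}
\newcommand{\hm}{\mathfrak h}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[The Blaschke condition]{The Blaschke condition in $\C^n$ for convex domains without smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Blaschke condition characterizes the zero divisors of the Nevanlinna class on every bounded convex domain in $\C^n$, and on every bounded $\C$-linearly convex domain of class $C^{1,1}$. No curvature or finite type is assumed. We also show that the characterization fails on a pseudoconvex domain of finite type in $\C^3$.
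\end{abstract}
\maketitle

\section{Introduction}

This paper asks how much of the geometry of the boundary is needed to describe the zeros of the Nevanlinna class in several variables. The description is the theorem of Henkin and Skoda, one of the principal applications of Cauchy-Fantappi\`e integrals. Like the $L^p$ theory of those integrals, it has depended on the boundary being both smooth and curved. Lanzani and Stein \cite{LS-1} proved that the Cauchy-Leray integral is bounded on $L^p$ for strongly $\C$-linearly convex domains of class $C^{1,1}$, and neither hypothesis can be dropped \cite{BL}, \cite{LS-2}. We shall see that the theorem on zeros survives far beyond the point where this integral breaks down: convexity alone is enough. Pseudoconvexity, on the other hand, is not. We first recall the background.

\subsection{Situation for $n=1$}
A holomorphic function $f$ on a domain $D$ belongs to the \emph{Nevanlinna class} if $\log^+|f|$ has a harmonic majorant. In the disc, the zero sequences of such functions are exactly those with $\sum(1-|a_k|)<\infty$. By conformal mapping, the answer for any bounded simply connected domain is $\sum g(a_k)<\infty$, where $g$ is the Green function, smoothed near its pole. The regularity of the boundary plays no role.

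\subsection{Problem for $n>1$}
The zeros now form a divisor $Z$. Let $\sigma_Z$ be its area measure, counted with multiplicity, and let $g$ be the smoothed Green function of the Laplacian. The \emph{Blaschke condition}
\begin{equation}\label{E:blaschke}
\int_Z g\,d\sigma_Z<\infty
\end{equation}
is necessary for $Z$ to be the divisor of a Nevanlinna function. On a domain of class $C^{1,1}$, $g$ is comparable to the distance to the boundary, and \eqref{E:blaschke} is the usual form of the condition. Its sufficiency meets two obstacles.

\medskip
\noindent$\bullet$\quad There are no Blaschke products. One has to solve the overdetermined equation $i\dee\deebar u=\theta$, where $\theta$ is a multiple of the current of integration on $Z$, with $u$ integrable on the boundary. The Green potential solves only the trace of this equation.

\medskip
\noindent$\bullet$\quad Condition \eqref{E:blaschke} treats all directions alike, while the solution operators for $\deebar$ need better control of $\theta$ in the complex tangential directions. This control, first found by Malliavin \cite{Ma}, is drawn from the curvature of the boundary.

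\subsection{The situation when $D$ is smooth and of finite type}
Henkin \cite{He} and Skoda \cite{Sk} proved the sufficiency of \eqref{E:blaschke} for smooth strongly pseudoconvex domains, under a necessary topological condition on $Z$. Their theorem was extended to complex ellipsoids by Bonami and Charpentier \cite{BC}, and to domains of finite type in $\C^2$ by Chang, Nagel and Stein \cite{CNS}. Convex domains of finite strict type were treated by Bruna, Charpentier and Dupain \cite{BCD}, and all convex domains of finite type by Cumenge \cite{Cu} and by Diederich and Mazzilli \cite{DM}. The linearly convex case of finite type is due to Charpentier, Dupain and Mounkaila \cite{CDM}. All these proofs use the finiteness of the type. Without it there are partial results, for instance for convex domains in $\C^2$ \cite{AC} and for weighted classes in the polydisc \cite{Ch}, \cite{An}. As far as we know, the problem has remained open both for smooth convex domains and for pseudoconvex domains of finite type in $\C^n$, $n\ge3$.

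\subsection{When $D$ is only convex: main result}
A bounded $C^1$ domain is \emph{$\C$-linearly convex} if it meets none of its complex tangent hyperplanes. Equivalently, the denominator $\Delta(w,z)=\langle\dee\rho(w),w-z\rangle$ of the Cauchy-Leray integral does not vanish for $w\in bD$ and $z\in D$. The lower bound $|\Delta(w,z)|\ge c|w-z|^2$ of \cite{LS-1} is not required. We prove the following (Theorem \ref{T:main} and Corollary \ref{C:zeros}).

\medskip
{\em Let $D\subset\C^n$ be any bounded convex domain, or any bounded $\C$-linearly convex domain of class $C^{1,1}$. A divisor in $D$ is the zero divisor of a function of the Nevanlinna class if and only if it satisfies the Blaschke condition.}
\medskip

The other open case has the opposite answer (Theorem \ref{T:counter}).

\medskip
{\em In the real-analytic pseudoconvex domain
\begin{equation}\label{E:Omega}
\Omega=\{z\in\C^3:\ |z_1|^8+|z_1^2z_2|^2+|z_2|^8+|z_3|^2<1\}
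\end{equation}
there is a divisor that satisfies the Blaschke condition and is not the zero divisor of any function of the Nevanlinna class.}

\subsection{Some elements of the proof}
We use no integral kernel for $\deebar$ and no estimate of Malliavin's type. Instead we take an arbitrary potential $U$ of $\theta$ and show that, as long as it is large compared with the Blaschke mass, its size can be halved by subtracting a pluriharmonic function.

The first point is how size is measured. From $n$ affine functions with no zeros in $D$, that is, from $n$ Cauchy-Leray denominators at once, we build positive pluriharmonic functions $H_w$. A stopping-time argument shows that sums $\Phi=\sum\alpha_jH_{w_j}^{-m}$ can majorize the local averages of any function with an integrable maximal function, at no cost in norm.

The second point is that $\log\Phi$ is plurisubharmonic, with gradient controlled by its own Levi form. So $\Phi$ may serve as a weight in H\"ormander's theorem, and $U/\Phi$ supplies the curvature which the boundary lacks. The outcome is a square function estimate by the \emph{geometric mean} of the Blaschke mass and the size of $U$. This is the source of the gain.

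Third, $U/\Phi$ has to be bounded, so we truncate $U$ from below at a large multiple of $\Phi$. The truncation is not plurisubharmonic, but it differs from $U$ on so small a set that the error can be absorbed.

\subsection{Further remarks}
The construction is nonlinear in $\theta$, and we make no claim about $L^p$ bounds for a linear operator. On the polydisc, the class considered here is larger than the Nevanlinna class of the distinguished boundary.

Several ingredients are borrowed. The boxes of Section \ref{S:geom} are, up to constants, those of McNeal \cite{Mc} and of Nikolov, Pflug and Zwonek \cite{NPZ}. The use of Brownian maximal functions goes back to \cite{BGS}, and the stopping-time argument is modeled on the atomic decomposition of tent spaces \cite{CMS}. Weights whose gradient is bounded by their Levi form come from Donnelly and Fefferman \cite{DoF}. Reaching exponents below $2$ by iterating $L^2$ estimates, with a weight made from the previous solution, is an idea of Berndtsson and P\u aun \cite{BP}. The domain \eqref{E:Omega} is a relative of Herbort's \cite{Her}, and the obstruction on it resembles Lindel\"of's for entire functions of integral order. Two recent results on neighboring questions, neither used here, are the $H^p$ corona theorem of Xing \cite{X} and the failure of bounded solvability of $\deebar$ in finite type, due to Du \cite{Du}.

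\subsection{Organization of the paper}
Section \ref{S:geom} sets up the geometry and constructs the functions $H_w$. The majorants are studied in Section \ref{S:max}. Section \ref{S:main} states the main theorem and contains the truncation and the weighted estimate, and Section \ref{S:proof} finishes the proof. The counterexample is in Section \ref{S:counter}. An appendix checks that our two classes of domains satisfy the hypotheses under which we work.

\section{Geometry of a $\C$-convex domain}\label{S:geom}

Throughout, $n\ge2$, $\delta(z)$ is the distance from $z$ to $bD$, and $\fint$ is an average with respect to Lebesgue measure $dV$. From now on $\Delta$ is the Laplacian. The Levi form of $F$ is written $LF(\xi)=\sum F_{j\bar k}\,\xi_j\bar\xi_k$.

A domain is \emph{$\C$-convex} if its nonempty intersections with complex lines are connected and simply connected. We use three standard facts; see \cite[Chapter 2]{APS} and \cite[\S4.6]{Ho-2}. Convex domains and bounded $\C$-linearly convex $C^1$ domains are $\C$-convex. A $\C$-convex domain is homeomorphic to a ball. Every point outside a $\C$-convex domain lies on a complex hyperplane that misses the domain, which is therefore pseudoconvex.

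\subsection{Norms and boxes}
Let $D$ be bounded and $\C$-convex. Let $\mathcal L$ be the set of nonconstant complex affine functions with no zero in $D$, and write $\ell'$ for the linear part of $\ell$. Then $\delta(w)=\inf_{\ell\in\mathcal L}|\ell(w)|/|\ell'|$ for $w\in D$. Put
\[
|\xi|_w=\sup_{\ell\in\mathcal L}\frac{|\ell'(\xi)|}{|\ell(w)|},\qquad \La(z,w)=1+|z-w|_w .
\]
We have $|\xi|_w\le|\xi|/\delta(w)$. If $|\xi|_w<1$, then no $\ell\in\mathcal L$ vanishes at $w+\xi$, so $w+\xi\in D$. In particular $|\cdot|_w$ is a norm. The inequalities
\begin{equation}\label{E:ell}
(1-|z-w|_w)\,|\ell(w)|\le|\ell(z)|\le\La(z,w)\,|\ell(w)|,\qquad \ell\in\mathcal L,
\end{equation}
give, for $z,w\in D$,
\begin{gather}
\delta(z)\le\La(z,w)\,\delta(w),\qquad |\xi|_w\le\La(z,w)\,|\xi|_z,\label{E:up}\\
\delta(z)\ge(1-r)\delta(w),\qquad |\xi|_z\le\frac{|\xi|_w}{1-r}\qquad\text{if }|z-w|_w\le r<1.\label{E:down}
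\end{gather}
Define the boxes $P_r(w)=\{z:|z-w|_w<r\}$. Let $P(w)=P_{1/2}(w)$, and let $V(w)$ be its volume.

Call a positive function $F$ \emph{tempered} if $F(z)\le C\La(z,w)^CF(w)$ for all $z,w\in D$. By \eqref{E:down}, such a function is comparable to $F(w)$ on $P_{3/4}(w)$. By \eqref{E:up}, $\delta$ and $V$ are tempered. For $r\le1/2$, the set $\{w:y\in P_r(w)\}$ lies between $P_{r/2}(y)$ and $P_{2r}(y)$. So Fubini's theorem gives, for $F\ge0$,
\begin{equation}\label{E:fubini}
\int_DF\,dV\approx\int_D\Big(\fint_{P_r(w)}F\Big)\,dV(w),\qquad r=\tfrac14,\ \tfrac12 .
\end{equation}

\subsection{Standing hypotheses}
Let $B_0=B(0,r_0)$ be a ball with closure in $D$, let $G$ be the Green function of $-\Delta$ on $D$, and set
\[
g(z)=\fint_{B_0}G(z,p)\,dV(p).
\]
Thus $g$ is bounded and superharmonic, and equals $G(\cdot,0)$ outside $B_0$. We shall assume that for some constant $C_0\ge1$ the following hold.

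\begin{itemize}
\item[(H1)] $B(0,2r_0)\subset D\subset B(0,1/r_0)$. For each $y\in D$, the set $B(y,2\delta(y))\setminus D$ contains a ball of radius $\delta(y)/C_0$, and
\[
\int_{D\cap B(y,r)}\delta^{-1/2}\,dV\le C_0\,r^{2n-1/2},\qquad r>0.
\]
\item[(H2)] For each $z\in D$ there is a polygonal path $\lambda(s)$ from $1$ to $0$ in $\C$, with at most $C_0$ edges and $|\lambda(s)|\le C_0$, such that $y(s)=\lambda(s)z$ stays in $D$. The length of this curve from $z$ to $y(s)$ is at most $C_0\,\delta(y(s))$.
\item[(H3)] $g(z)\le C_0\,\La(z,w)^{C_0}g(w)$ for all $z,w\in D$.
\end{itemize}

\begin{proposition}\label{P:hyp}
Let $D\ni0$ be a bounded domain which is either convex, or $\C$-linearly convex and of class $C^{1,1}$. Let $r_0$ be so small that $B(0,4r_0)\subset D\subset B(0,1/r_0)$. Then for all small $\epsilon>0$ the domains $D_\epsilon=\{z\in D:\delta(z)>\epsilon\}$ are $\C$-convex and satisfy {\rm(H1)--(H3)} with one constant $C_0$. In the convex case $C_0$ depends only on $n$ and $r_0$.
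\end{proposition}

The proof is in the appendix. In all the lemmas and propositions that follow, $D$ is a $\C$-convex domain satisfying (H1)--(H3). The constants implicit in $\lesssim$ and $\approx$ depend only on $n$, $r_0$ and $C_0$. Note that $g\approx1$ on $B_0$.

\subsection{Pluriharmonic functions adapted to the boxes}
Fix $w\in D$. Among the $n$-tuples in $\mathcal L$ with $\ell_j(w)=1$, choose $\ell_1,\dots,\ell_n$ so that $|\det(\ell_1',\dots,\ell_n')|$ is at least half of its supremum. By Cramer's rule, each $\ell'/\ell(w)$ is a combination of the $\ell_j'$ with coefficients of modulus at most $2$. Hence
\begin{equation}\label{E:basis}
\max_j|\ell_j'(\xi)|\le|\xi|_w\le2n\max_j|\ell_j'(\xi)|,\qquad 1+\sum_j|\ell_j(z)|\approx\La(z,w).
\end{equation}
Take the branch of $\log\ell_j$ on $D$ that vanishes at $w$. Along a segment in $D$ the argument of $\ell_j$ changes by less than $\pi$, so $|\arg\ell_j|\le2\pi C_0$ by (H2). With $\gamma=1/(8C_0)$ we define
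\[
H_w=1+\sum_{j=1}^n\Re\,\ell_j^{\,\gamma}.
\]
This function is pluriharmonic, and $\Re\ell_j^\gamma\ge|\ell_j|^\gamma/\sqrt2$. So by \eqref{E:basis} and \eqref{E:ell},
\begin{equation}\label{E:H}
1\le H_w(z)\approx\La(z,w)^\gamma,\qquad H_w(z)\lesssim\La(z,y)^\gamma H_w(y)\qquad(y,z\in D).
\end{equation}
We fix once and for all an exponent $m$ with $\gamma m=C_0+2n+1$.

\begin{lemma}\label{L:green}
There is a plurisubharmonic function $\varphi_0$ on $D$ with $e^{-\varphi_0}\approx g$.
\end{lemma}
\begin{proof}
Each function $-\log g(w)-m\log H_w$ is plurisubharmonic. By (H3) and \eqref{E:H} it is at most $-\log g+C$ on $D$, and at the point $w$ it is at least $-\log g(w)-C$. Let $\varphi_0$ be the upper regularization of the supremum over $w$.
\end{proof}

\subsection{Two local estimates}
\begin{lemma}\label{L:psh}
Let $U$ be smooth and plurisubharmonic on $P_{3/4}(w)$. Then
\begin{itemize}
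\item[(a)] $U(w)\lesssim\big(\fint_{P(w)}(U^+)^{1/2}\big)^2$;
\item[(b)] if $U\le0$, then $\big(\fint_{P(w)}|U|^4\big)^{1/4}\lesssim\inf_{P(w)}|U|$.
\end{itemize}
\end{lemma}
\begin{proof}
Use $\ell_j-1$ as coordinates. By \eqref{E:basis}, $P(w)$ becomes a convex set lying between two balls of fixed radii, and $P_{3/4}(w)$ contains a fixed neighborhood of it. Now (a) is the local maximum principle for subharmonic functions \cite[Theorem 9.20]{GT}. For (b), recall that the nonpositive plurisubharmonic functions on a ball that are $\ge-1$ at some point of the concentric ball of half the radius form a bounded set in $L^4_{\rm loc}$; see \cite[\S4.1]{Ho-2}. Apply this along a chain of boundedly many balls.
\end{proof}

\section{Maximal functions and majorants}\label{S:max}

\subsection{Brownian maximal functions}
Let $X_t$ be Brownian motion with generator $\Delta$, and $\tau$ its exit time from $D$. We write $\PP_z,\E_z$ when $X_0=z$, and $\E$ when $X_0$ is uniformly distributed on $B_0$. Then
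\begin{equation}\label{E:occupation}
\E\int_0^\tau F(X_t)\,dt=\int_DFg\,dV .
\end{equation}
We set
\[
F^*=\sup_{t<\tau}|F(X_t)|,\qquad\|F\|_*=\E F^* .
\]
For smooth $F$, It\^o's formula reads
\begin{equation}\label{E:ito}
F(X_t)=F(X_0)+Q_t+\int_0^t\Delta F(X_s)\,ds,
\end{equation}
where $Q$ is a local martingale with quadratic variation $2\int_0^t|\nabla F(X_s)|^2ds$. For this, and for the inequalities of Doob and Davis, see \cite{RY}.

A function $\nu\ge0$ will be called a \emph{Carleson density} if $\E_z\int_0^\tau\nu(X_t)\,dt\lesssim1$ for all $z\in D$. For such $\nu$ and any lower semicontinuous $F\ge0$,
\begin{equation}\label{E:carleson}
\int_DF\nu g\,dV\lesssim\|F\|_* .
\end{equation}
Indeed, by \eqref{E:occupation} and the strong Markov property, $\int_{\{F>\alpha\}}\nu g\,dV$ is at most a constant times the probability of entering $\{F>\alpha\}$. One then integrates in $\alpha$.

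The \emph{shadow} of a point $w\in D$ is the set
\[
S(w)=\{x\in bD:\ \operatorname{dist}(x,P(w))\le3\delta(w)\}.
\]

\begin{lemma}\label{L:shadow}
{\rm(a)} For $a>0$, the function $a^{-2}\one_{\{\delta\le a\}}$ is a Carleson density.

{\rm(b)} If the shadows $S(w_j)$ are disjoint, then $\sum_j\delta(w_j)^{-2}\one_{P(w_j)}$ is a Carleson density.

{\rm(c)} If $S(w)$ meets $S(w')$ and $\delta(w)\le2\delta(w')$, then $\La(w,w')\lesssim1$.
\end{lemma}
\begin{proof}
By (H1) and scaling there is $c>0$ with the following property. With probability at least $c$, a path started at $y$ leaves $D$ before time $\delta(y)^2$ and before leaving $B(y,2\delta(y))$.

For (a), let $T_1$ be the first time at which $\delta\le a$, and $T_{i+1}$ the first such time after $T_i+a^2$. The time spent in $\{\delta\le a\}$ is at most $a^2\#\{i:T_i<\tau\}$, and $\PP_z(T_i<\tau)\le(1-c)^{i-1}$.

For (b), note that $\delta\le\frac32\delta(w)$ on the closure of $P(w)$. By (a) and the strong Markov property,
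\[
\E_z\int_0^\tau\one_{P(w)}(X_t)\,dt\lesssim\delta(w)^2\,\PP_z\big(X\text{ hits }\overline{P(w)}\text{ before }\tau\big)\le\frac{\delta(w)^2}{c}\,\PP_z\big(X_\tau\in S(w)\big).
\]
Now sum over the $w_j$.

For (c), take $y\in\overline{P(w)}$ and $y'\in\overline{P(w')}$ with $|y-y'|\le9\delta(w')$. Then $|y-w'|_{w'}\le10$. By \eqref{E:up} and \eqref{E:down}, $|w-y|_{w'}\le\La(y,w')\,|w-y|_y\le11$.
\end{proof}

\subsection{A cone of majorants}
Let $\mathcal M$ be the set of nonempty countable sums
\[
\Phi=\sum_j\alpha_jH_{w_j}^{-m},\qquad\alpha_j>0,\quad w_j\in D,
\]
for which $\|\Phi\|_*<\infty$. By \eqref{E:H} such a series converges locally uniformly, and $1/\Phi$ is tempered, with uniform constants. Since $H_{w_j}$ is positive and harmonic, the series can be differentiated termwise. So $\Phi$ is smooth, and
\begin{equation}\label{E:leviPhi}
L\Phi(\xi)=m(m+1)\sum_j\alpha_jH_{w_j}^{-m-2}\,|\dee H_{w_j}(\xi)|^2 .
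\end{equation}
The Cauchy-Schwarz inequality now gives the property on which the proof depends:
\begin{equation}\label{E:selfbound}
|\dee\Phi(\xi)|^2\le\frac m{m+1}\,\Phi\,L\Phi(\xi),\qquad\text{hence}\qquad L\log\Phi\ge\frac{L\Phi}{(m+1)\Phi}.
\end{equation}

\begin{lemma}\label{L:cone}
{\rm(a)} $\|H_w^{-m}\|_*\lesssim V(w)\,g(w)\,\delta(w)^{-2}$.

{\rm(b)} If $\Phi\in\mathcal M$, then $\sup_{B_0}\Phi\lesssim\|\Phi\|_*$ and $\int_Dg\,\Delta\Phi\,dV\le\|\Phi\|_*$. Also $\Phi$ has a harmonic majorant $\hm$ with $\hm(0)\le\|\Phi\|_*$.

{\rm(c)} If $\Phi\in\mathcal M$, then $\sup_{P_{1/4}(w)}\Delta\Phi\lesssim\fint_{P(w)}\Delta\Phi$.
\end{lemma}
\begin{proof}
Let $\tau_k$ be the exit times from an exhaustion of $D$ by smooth relatively compact domains containing $\overline{B_0}$.

(a) Put $\psi=(1+\sum|\ell_j|^2)^{-\gamma m/2}$, so that $\psi\approx H_w^{-m}\approx\La(\cdot,w)^{-\gamma m}$. Since $|\ell_j'|\le1/\delta(w)$, we have $|\Delta\psi|\lesssim\delta(w)^{-2}\psi$. The function $H_w^{-m/2}$ is subharmonic. Doob's $L^2$ inequality and \eqref{E:ito} therefore give
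\[
\|H_w^{-m}\|_*\lesssim\sup_k\E\,\psi(X_{\tau_k})\le\fint_{B_0}\psi+\int_Dg\,|\Delta\psi|\,dV\lesssim\delta(w)^{-2}\int_Dg\psi\,dV.
\]
By (H3) the last integral is $\lesssim g(w)\int_{\C^n}\La(z,w)^{-2n-1}dV(z)\approx g(w)V(w)$.

(b) The first bound holds because $1/\Phi$ is tempered and $\fint_{B_0}\Phi\le\|\Phi\|_*$. The second follows from \eqref{E:ito} and \eqref{E:occupation}. The harmonic functions $\E_z\Phi(X_{\tau_k})$ majorize $\Phi$ and increase with $k$. Their values at $0$ equal their averages on $B_0$, and so are at most $\|\Phi\|_*$. Let $\hm$ be their limit.

(c) In each term of \eqref{E:leviPhi}, $H_{w_j}$ is comparable to a constant on $P(w)$, and $|\nabla H_{w_j}|^2$ is plurisubharmonic. For $y\in P_{1/4}(w)$, apply the sub-mean value inequality on the set $\{z:|z-y|_w<1/4\}\subset P(w)$.
\end{proof}

\subsection{Construction of majorants}
\begin{proposition}\label{P:majorant}
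Let $W$ be continuous on $D$, and suppose $\|W\|_*\le b$ with $0<b<\infty$. Then there is $\Phi\in\mathcal M$ with $\|\Phi\|_*\lesssim b$ and
\[
\Big(\fint_{P(w)}|W|^{1/2}\Big)^2\le\Phi(w)\qquad\text{for all }w\in D.
\]
\end{proposition}
\begin{proof}
For $k\in\mathbb Z$ let $\mathcal W_k$ be the set of $w$ with $\fint_{P(w)}|W|^{1/2}>2^k$. We select points $w_{k,j}\in\mathcal W_k$ as in Vitali's lemma. Go through the dyadic ranges of $\delta$ in decreasing order, and at each stage enlarge the selection maximally, keeping the shadows disjoint. The selection is countable, since each shadow has interior points in $bD$. For every $w\in\mathcal W_k$ there is a $j$ such that $S(w)$ meets $S(w_{k,j})$ and $\delta(w)\le2\delta(w_{k,j})$. Then $H_{w_{k,j}}(w)\lesssim1$, by Lemma \ref{L:shadow}(c) and \eqref{E:H}. Hence, if $C$ is large enough, the function
\[
\Phi=bH_0^{-m}+C\sum_k4^k\sum_jH_{w_{k,j}}^{-m}
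\]
satisfies the required pointwise inequality.

To estimate its norm, let $F_k$ equal $|W|^{1/2}$ where $|W|^{1/2}>2^{k-1}$, and $0$ elsewhere. Its average on each $P(w_{k,j})$ is at least $2^{k-1}$. Let $\nu_k$ be the Carleson density that Lemma \ref{L:shadow}(b) attaches to the points $w_{k,j}$. By Lemma \ref{L:cone}(a), (H3) and \eqref{E:carleson},
\[
2^k\sum_j\|H_{w_{k,j}}^{-m}\|_*\lesssim\int_DF_k\nu_kg\,dV\lesssim\E\big[(W^*)^{1/2}\one_{\{(W^*)^{1/2}>2^{k-1}\}}\big].
\]
Multiplying by $2^k$ and summing over $k$ gives $\|\Phi\|_*\lesssim b+\E W^*\lesssim b$.
\end{proof}

We say that $\Phi\in\mathcal M$ \emph{dominates} a function $U$ if
\[
\fint_{P(w)}|U|^4\le\Phi(w)^4\qquad\text{for all }w\in D .
\]
We let $Y(U)$ be the infimum of $\|\Phi\|_*$ over all such $\Phi$. It is finite when $U$ is bounded, because $H_0$ is bounded on $D$. If $U$ is plurisubharmonic and $\Phi$ dominates it, then $U\le\Phi$, by the sub-mean value inequality on $P(w)$.

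\section{Main Theorem}\label{S:main}

\subsection{Statement}
Let $\theta$ be a closed positive $(1,1)$-current. We normalize its trace measure $\mu$ so that $\mu=\Delta u$ wherever $\theta=i\dee\deebar u$.

\begin{theorem}\label{T:main}
Let $D$, $r_0$ be as in Proposition \ref{P:hyp}, and let $\theta$ be a closed positive $(1,1)$-current on $D$. The following are equivalent:
\begin{itemize}
\item[(i)] $M:=\int_Dg\,d\mu<\infty$;
\item[(ii)] $\theta=i\dee\deebar u$ for a plurisubharmonic function $u$ that has a nonnegative harmonic majorant $\hm$.
\end{itemize}
When they hold, $u$ and $\hm$ can be chosen so that $\hm(0)+\int_{B_0}|u|\,dV\le CM$. The constant $C$ depends only on $D$ and $r_0$, and for convex $D$ only on $n$ and $r_0$.
\end{theorem}

\begin{corollary}\label{C:zeros}
A divisor $Z$ in such a domain is the zero divisor of a function of the Nevanlinna class if and only if it satisfies \eqref{E:blaschke}.
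\end{corollary}

Indeed, $D$ is pseudoconvex and contractible, so $Z$ is the divisor of some holomorphic $f_0$. For $\theta=i\dee\deebar\log|f_0|$, the measure $\mu$ is a constant multiple of $\sigma_Z$. If $u$ is as in (ii), then $u-\log|f_0|=\Re F$ with $F$ holomorphic, and $f=f_0e^F$ is the function sought. Conversely, for a Nevanlinna function $f$ with divisor $Z$, (ii) holds with $u=\log|f|$.

The theorem rests on the following proposition, which concerns domains satisfying (H1)--(H3).

\begin{proposition}\label{P:improve}
Let $U$ be smooth and plurisubharmonic on $D$, with $M=\int_Dg\,\Delta U\,dV<\infty$, and let $\Phi_0\in\mathcal M$ dominate $U$. For every $K\ge K_0(n,r_0,C_0)$ there is a real pluriharmonic function $h$ on $D$ such that
\[
Y(U-h)\lesssim K^{-1}\|\Phi_0\|_*+K^2M .
\]
\end{proposition}

We prepare its proof in the next two subsections. None of the implicit constants will depend on $K$.

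\subsection{Truncation}
Put $\Phi=K\Phi_0$ and $\mathcal E=\{U<-\Phi\}$. Since $\Phi_0\approx\Phi_0(w)$ on $P(w)$, Chebyshev's inequality gives
\begin{equation}\label{E:small}
\fint_{P(w)}\one_{\mathcal E}\lesssim K^{-4},\qquad\fint_{P(w)}|U|\one_{\mathcal E}\lesssim K^{-3}\Phi_0(w).
\end{equation}
Fix a smooth convex function $\chi$ on $\mathbb R$ with $\chi(t)=t$ for $t\ge-1$ and $\chi(t)=-2$ for $t\le-3$. The function $\kappa(t)=t\chi'(t)-\chi(t)$ is nonincreasing, takes values in $[0,2]$, and vanishes for $t\ge-1$. Define
\[
T=\Phi\,\chi(U/\Phi).
\]
Then $T$ is smooth, and
\begin{equation}\label{E:T}
-2\Phi\le T\le\Phi,\qquad0\le T-U\le|U|\one_{\mathcal E}.
\end{equation}
With $t=U/\Phi$ we have $\dee T=\chi'(t)\,\dee U-\kappa(t)\,\dee\Phi$. Differentiating again, we find $LT=\Theta_+-\Theta_-$, where
\[
\Theta_+=\chi'(t)\,LU+\Phi\,\chi''(t)\,|\dee t|^2,\qquad\Theta_-=\kappa(t)\,L\Phi .
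\]
Both forms are nonnegative. Since $\kappa\le2$, the function $\Psi=T+4\Phi$ satisfies
\begin{equation}\label{E:Psi}
\Theta:=\Theta_++\Theta_-\le L\Psi,\qquad2\Phi\le\Psi\le5\Phi .
\end{equation}
Let $\mu_\pm$ be four times the trace of $\Theta_\pm$, so that $\Delta T=\mu_+-\mu_-$. Set
\[
M_1=\int_Dg\,(\mu_++\mu_-)\,dV .
\]

\begin{lemma}\label{L:mass}
We have $M_1\lesssim M+K^{-3}\|\Phi_0\|_*$.
\end{lemma}
\begin{proof}
First, $\mu_-\le2\,\one_{\mathcal E}\,\Delta\Phi$. By \eqref{E:small} and Lemma \ref{L:cone}(c),
\[
\fint_{P_{1/4}(w)}g\mu_-\lesssim K^{-4}\fint_{P(w)}g\,\Delta\Phi .
\]
So \eqref{E:fubini} and Lemma \ref{L:cone}(b) give
\[
\int_Dg\mu_-\,dV\lesssim K^{-4}\|\Phi\|_*=K^{-3}\|\Phi_0\|_* .
\]

For $\mu_+$, take $a<r_0/4$ and a smooth cutoff $0\le\eta\le1$, equal to $0$ where $\delta\le a$ and to $1$ where $\delta\ge2a$, with $|\nabla\eta|^2+|\Delta\eta|\lesssim a^{-2}$. Then
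\[
\int_Dg\eta\,\mu_+\,dV=\int_Dg\eta\,(\mu_-+\Delta U)\,dV+\int_D(T-U)\,\Delta(g\eta)\,dV .
\]
We have $\Delta g\le0$. Also $|\nabla g|\lesssim g/\delta$ where $\delta\le2a$, because $g$ is positive and harmonic outside $\overline{B_0}$. Hence $\Delta(g\eta)\le Ca^{-2}g\,\one_{\{\delta\le2a\}}$. By \eqref{E:T}, \eqref{E:fubini} and \eqref{E:small}, the last integral is at most a constant times
\[
K^{-3}a^{-2}\int_{\{\delta\le4a\}}\Phi_0\,g\,dV .
\]
This is $\lesssim K^{-3}\|\Phi_0\|_*$ by Lemma \ref{L:shadow}(a) and \eqref{E:carleson}. Let $a\to0$ and apply Fatou's lemma.
\end{proof}

\subsection{The weighted estimate}
We use H\"ormander's theorem \cite{Ho-1} in the following form; see \cite[Th\'eor\`eme 4.1]{De} and \cite[Theorem A.1]{Bl}. Let $\varphi$ be plurisubharmonic on a pseudoconvex domain, and let $f=\sum f_k\,d\bar z_k$ be smooth and $\deebar$-closed. Suppose that $|\sum f_k\bar\xi_k|^2\le\beta\,L\varphi(\xi)$ for all $\xi$, in the sense of distributions, where $\beta\ge0$ is continuous. Then $\deebar v=f$ has a solution with
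\[
\int|v|^2e^{-\varphi}\,dV\le\int\beta\,e^{-\varphi}\,dV .
\]

\begin{lemma}\label{L:weighted}
There is a real pluriharmonic function $h$ on $D$ such that
\[
\int_D|\nabla(T-h)|^2\,\frac g\Phi\,dV\lesssim M_1 .
\]
\end{lemma}
\begin{proof}
\emph{Step 1. The weight.} Let $q=\Psi/\Phi$, so $2\le q\le5$. Expanding $L(q\Phi)$ gives
\[
Lq=\frac{L\Psi}\Phi-q\,\frac{L\Phi}\Phi-2\Re\Big(\dee q\,\frac{\overline{\dee\Phi}}\Phi\Big).
\]
By \eqref{E:selfbound}, therefore,
\[
L(e^q)=e^q\big(Lq+|\dee q|^2\big)\ge e^q\Big(\frac{L\Psi}\Phi-q\,\frac{L\Phi}\Phi-\frac{|\dee\Phi|^2}{\Phi^2}\Big)\ge e^q\,\frac{L\Psi-6L\Phi}\Phi .
\]
Put $c_1=e^{-5}/(6(m+1))$ and
\[
\varphi=\log\Phi+c_1e^q+\varphi_0,
\]
with $\varphi_0$ from Lemma \ref{L:green}. By \eqref{E:selfbound}, the Levi form of $\log\Phi$ absorbs the negative term above. Together with \eqref{E:Psi} this shows that $\varphi$ is plurisubharmonic, and
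\[
L\varphi\ge c_1\,\frac{\Theta}\Phi,\qquad e^{-\varphi}\approx\frac g\Phi .
\]

\emph{Step 2. Solving $\deebar$.} For each $j$, consider $f=\deebar(\dee T/\dee z_j)$. The Cauchy-Schwarz inequality for the forms $\Theta_\pm$ gives
\[
\Big|\sum_kT_{j\bar k}\,\bar\xi_k\Big|^2\le(\mu_++\mu_-)\,\Theta(\xi)\le c_1^{-1}(\mu_++\mu_-)\,\Phi\,L\varphi(\xi).
\]
So H\"ormander's theorem provides $v=(v_1,\dots,v_n)$ such that the functions $A_j=\dee T/\dee z_j-v_j$ are holomorphic, and
\begin{equation}\label{E:v}
\int_D|v|^2\,\frac g\Phi\,dV\lesssim M_1 .
\end{equation}

\emph{Step 3. Integrating the form $A=\sum A_j\,dz_j$.} The functions
\[
A_{kj}=\frac{\dee A_j}{\dee z_k}-\frac{\dee A_k}{\dee z_j}=\frac{\dee v_k}{\dee z_j}-\frac{\dee v_j}{\dee z_k}
\]
are holomorphic. Averaging against a smooth radial bump and integrating by parts, we get
\[
|A_{kj}(y)|\lesssim\frac1{\delta(y)}\fint_{B(y,\delta(y)/2)}|v| .
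\]
Define
\[
F(z)=\int_0^1\sum_jA_j(\lambda z)\,z_j\,d\lambda,
\]
where the integral is taken along any path in $\{\lambda\in\C:\lambda z\in D\}$. This set is connected and simply connected, so $F$ is well defined. It is holomorphic, because one path serves for all nearby $z$. Differentiating under the integral gives
\[
\frac{\dee F}{\dee z_k}(z)-A_k(z)=\int_0^1\lambda\sum_jz_j\,A_{kj}(\lambda z)\,d\lambda .
\]
We integrate along the path of (H2). Suppose that a point $y$ lies in the ball $B(y(s),\delta(y(s))/2)$. Then $\delta(y)\approx\delta(y(s))$, and the curve from $z$ to $y(s)$ has length $\lesssim\delta(y)$. Consequently, for a suitable $C$,
\[
|\dee F-A|(z)\lesssim\int_{R(z)}|v|\,\delta^{-2n}\,dV,\qquad R(z)=\{y\in D:|y-z|\le C\delta(y)\}.
\]

On $R(z)$ we have $\delta(y)\gtrsim\delta(z)$, and the part of $R(z)$ where $\delta(y)\approx r$ has volume $\lesssim r^{2n}$. Thus $\int_{R(z)}\delta^{-2n-1/2}\,dV\lesssim\delta(z)^{-1/2}$, and by the Cauchy-Schwarz inequality
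\[
|\dee F-A|^2(z)\lesssim\delta(z)^{-1/2}\int_{R(z)}|v|^2\,\delta^{-2n+1/2}\,dV .
\]
For $y\in R(z)$ we also have $\La(z,y)\lesssim1$. Since $g$ and $1/\Phi$ are tempered, it follows that $(g/\Phi)(z)\lesssim(g/\Phi)(y)$. Multiply the last display by $(g/\Phi)(z)$, integrate in $z$, and use the integral bound in (H1) with $r=C\delta(y)$. The result is
\[
\int_D|\dee F-A|^2\,\frac g\Phi\,dV\lesssim\int_D|v|^2\,\frac g\Phi\,dV .
\]
Finally let $h=2\Re F$. The function $T-h$ is real, and $\dee(T-h)=\sum v_j\,dz_j+(A-\dee F)$. So the lemma follows from \eqref{E:v}.
\end{proof}

\section{Proof of the main theorem}\label{S:proof}

\subsection{Proof of Proposition \ref{P:improve}}
Take $h$ from Lemma \ref{L:weighted}, and add a constant to it so that $W=T-h$ has mean zero on $B_0$. We estimate the three terms of \eqref{E:ito} for $W$.

By Poincar\'e's inequality on $B_0$ and Lemma \ref{L:cone}(b),
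\[
\E|W(X_0)|\lesssim\Big(\int_{B_0}|\nabla W|^2\,dV\Big)^{1/2}\lesssim\big(\|\Phi\|_*M_1\big)^{1/2}.
\]
By Davis's inequality, the Cauchy-Schwarz inequality and \eqref{E:occupation},
\begin{align*}
\E\sup_{t<\tau}|Q_t|&\lesssim\E\Big(\int_0^\tau|\nabla W(X_t)|^2\,dt\Big)^{1/2}\\
&\le(\E\,\Phi^*)^{1/2}\Big(\E\int_0^\tau\frac{|\nabla W|^2}{\Phi}(X_t)\,dt\Big)^{1/2}\lesssim\big(\|\Phi\|_*M_1\big)^{1/2}.
\end{align*}
The drift contributes at most $\int_Dg\,|\Delta T|\,dV\le M_1$. Since $\|\Phi\|_*=K\|\Phi_0\|_*$, Lemma \ref{L:mass} yields
\[
\|W\|_*\lesssim M+K^{-1}\|\Phi_0\|_*+\big(KM\|\Phi_0\|_*\big)^{1/2}\lesssim K^{-1}\|\Phi_0\|_*+K^2M=:b .
\]
Let $\Phi_1\in\mathcal M$ be the majorant of $W$ given by Proposition \ref{P:majorant}, so that $\|\Phi_1\|_*\lesssim b$.

It remains to pass from $W$ to the plurisubharmonic function $U_1=U-h$. By \eqref{E:T}, $U_1\le W$ everywhere and $U_1=W$ outside $\mathcal E$. Lemma \ref{L:psh}(a) gives $U_1\le C\Phi_1$ on $D$, and hence $U_1\le C'\Phi_1(w)$ on $P_{3/4}(w)$. If $K_0$ is large, then by \eqref{E:small} the set $\mathcal E$ fills at most half of $P(w)$. The set where $|W|>9\Phi_1(w)$ fills at most a third. So $|U_1|\le9\Phi_1(w)$ at some point of $P(w)$. Applying Lemma \ref{L:psh}(b) to $U_1-C'\Phi_1(w)$, we see that a fixed multiple of $\Phi_1$ dominates $U_1$. Thus $Y(U-h)\lesssim b$. \qed

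\subsection{An a priori estimate}
\begin{corollary}\label{C:apriori}
Let $u$ be bounded, smooth and plurisubharmonic on $D$, and suppose $\int_Dg\,\Delta u\,dV\le M$ with $0<M<\infty$. Then there are a real pluriharmonic $h$ and a positive harmonic $\hm$ on $D$ such that
\[
u-h\le\hm,\qquad\hm(0)+\int_{B_0}|u-h|\,dV\lesssim M .
\]
\end{corollary}
\begin{proof}
Let $\underline Y$ be the infimum of $Y(u-h)$ over all real pluriharmonic $h$. It is finite because $u$ is bounded. Proposition \ref{P:improve} gives $\underline Y\le C(K^{-1}\underline Y+K^2M)$. Fixing $K\ge\max(K_0,2C)$, we get $\underline Y\lesssim M$. So some $u-h$ is dominated by a $\Phi\in\mathcal M$ with $\|\Phi\|_*\lesssim M$. In particular $u-h\le\Phi$, and Lemma \ref{L:cone}(b) provides $\hm$. For $w\in B_0$ we have $P(w)\supset B(w,r_0/2)$ and $\Phi(w)\lesssim M$. Covering $B_0$ by boundedly many such balls gives the integral bound.
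\end{proof}

\subsection{Passage to the limit}
Now let $D$ and $\theta$ be as in Theorem \ref{T:main}. If (ii) holds, then $\hm-u$ is nonnegative and superharmonic. By the Riesz decomposition it majorizes the Green potential of $\mu$, and averaging over $B_0$ gives (i).

Assume (i). As $D$ is pseudoconvex and contractible, $\theta=i\dee\deebar u_0$ for some plurisubharmonic $u_0$. Let $g_\epsilon$ be the function $g$ of the domain $D_\epsilon$, extended by zero. It is continuous, has compact support in $D$, and satisfies $g_\epsilon\le g$. So we can mollify $u_0$, at a scale smaller than $\epsilon$, to obtain a function $u_\epsilon$ which is smooth and plurisubharmonic near $\overline{D_\epsilon}$ and has
\[
\int_{D_\epsilon}g_\epsilon\,\Delta u_\epsilon\,dV\le M+\epsilon .
\]
By Proposition \ref{P:hyp}, Corollary \ref{C:apriori} applies on $D_\epsilon$ with a constant independent of $\epsilon$. It gives $h_\epsilon$ and $\hm_\epsilon$ with
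\[
u_\epsilon-h_\epsilon\le\hm_\epsilon,\qquad\hm_\epsilon(0)+\int_{B_0}|u_\epsilon-h_\epsilon|\,dV\le C(M+\epsilon).
\]
By Harnack's theorem, $\hm_\epsilon$ converges locally uniformly along a sequence $\epsilon\to0$ to a harmonic function $\hm\ge0$ on $D$. The plurisubharmonic functions $u_\epsilon-h_\epsilon$ are then locally bounded above, and they are bounded in $L^1(B_0)$. So a subsequence converges in $L^1_{\rm loc}(D)$ to a plurisubharmonic function $u$. We have $i\dee\deebar u=\lim i\dee\deebar u_\epsilon=\theta$ and $u\le\hm$, and the bound passes to the limit. This proves Theorem \ref{T:main}. \qed

\section{A counterexample of finite type}\label{S:counter}

Write $\phi=|z_1|^8+|z_1^2z_2|^2+|z_2|^8$, so that the domain \eqref{E:Omega} is $\Omega=\{\phi+|z_3|^2<1\}$. It is a bounded, pseudoconvex, complete Reinhardt domain. Its defining function has positive radial derivative on $b\Omega$, so the boundary is real-analytic, and therefore of finite type \cite{DF}. Since $\Omega$ is contractible, there is no topological obstruction.

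\begin{theorem}\label{T:counter}
There is a divisor in $\Omega$ which satisfies \eqref{E:blaschke} and is not the zero divisor of any function of the Nevanlinna class of $\Omega$.
\end{theorem}

\subsection{Two integrals}
Let $\omega$ be harmonic measure for $\Omega$ at the origin. It is invariant under rotations of the three variables, and is comparable to surface measure. By the coarea formula it is thus comparable to $d(\arg z_3)\,dV(z_1,z_2)$ on $\{\phi<1\}$. For a large integer $N$ put
\[
a=N^{-5/32},\qquad\zeta=z_1z_3^N/a .
\]
On $b\Omega$ we have $|\zeta|\le a^{-1}|z_1|\exp(-N|z_1|^4|z_2|^2/2)$. Using $\log^+|\zeta|\le|\zeta|\one_{\{|z_1|>a\}}$ and integrating first in $z_2$, we find
\begin{equation}\label{E:upper}
\int_{b\Omega}\log^+|\zeta|\,d\omega\lesssim\frac1{Na}\int_{|z_1|>a}\frac{dV(z_1)}{|z_1|^3}\approx\frac1{Na^2}=N^{-11/16}.
\end{equation}
Let $\mathcal A^-$ and $\mathcal A^+$ be the subsets of $b\Omega$ on which $|z_1^2z_2|<N^{-1/2}$ and, respectively,
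\[
N^{-6/32}<|z_1|<a,\qquad2e^3a<|z_1|<N^{-4/32}.
\]
On both sets $\phi\le3/N$, and so $e^{-3}\le|z_3|^N\le1$. Hence $|\zeta|<1$ on $\mathcal A^-$ and $|\zeta|>2$ on $\mathcal A^+$. For fixed $z_1$, the variable $z_2$ ranges over a disc of area $\pi/(N|z_1|^4)$. Therefore
\begin{equation}\label{E:lower}
\int_{\mathcal A^\pm}|\zeta|^2\,d\omega\approx\frac1{Na^2}\int\frac{dV(z_1)}{|z_1|^2}\approx N^{-11/16}\log N,
\end{equation}
where the middle integral is over the corresponding annulus.

\subsection{Proof of Theorem \ref{T:counter}}
For $j\ge j_0$, with $j_0$ large, let $N_j=2^{j^3}$, and let $\zeta_j$ be the corresponding function $\zeta$. Put
\[
m_j=\lceil j^{-2}N_j^{11/16}\rceil,\qquad p_j=\prod_{l=1}^{m_j}\big(1-e^{il/(2m_j)}\zeta_j\big),\qquad u_j=\log|p_j| .
\]
The $\zeta_j$ tend to $0$ locally uniformly in $\Omega$. So the sum $Z$ of the divisors of the $p_j$ is locally finite, and it misses the origin. By Green's formula, Jensen's formula in the variable $z_1$, and \eqref{E:upper},
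\[
\int_\Omega G(\cdot,0)\,\Delta u_j=\int_{b\Omega}u_j\,d\omega=m_j\int_{b\Omega}\log^+|\zeta_j|\,d\omega\lesssim j^{-2}.
\]
Since $g\le G(\cdot,0)$, the divisor $Z$ satisfies \eqref{E:blaschke}.

Suppose that $Z$ is the divisor of $f$, and that $u=\log|f|\le\hm$ with $\hm\ge0$ harmonic. Then $|u|\le2\hm-u$, so
\begin{equation}\label{E:means}
\int_{b\Omega}|u(rx)|\,d\omega(x)\le2\hm(0)-u(0)<\infty,\qquad0<r<1 .
\end{equation}
Consider the Fourier component
\[
\Pi_jF(z)=\fint_{[0,2\pi]^3}F(e^{it_1}z_1,e^{it_2}z_2,e^{it_3}z_3)\,e^{-2i(t_1+N_jt_3)}\,dt .
\]
For $k\ne j$ we have $\Pi_ju_k=0$, because $u_k$ is invariant under the rotations with $t_1+N_kt_3=0$. On any relatively compact Reinhardt subdomain, $u-\sum_{k\le J}u_k$ is pluriharmonic for large $J$. Hence $\Pi_j(u-u_j)$ is pluriharmonic on $\Omega$, and its power series shows that it is a constant multiple of $\zeta_j^2$. The second Fourier component of $\log|1-\zeta|$ in $\arg\zeta$ is $-\frac14\zeta^2\min(1,|\zeta|^{-4})$. So for some $c_j\in\C$,
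\[
\Pi_ju=s_j\,\zeta_j^2\Big(c_j-\tfrac14\min(1,|\zeta_j|^{-4})\Big),\qquad s_j=\sum_{l=1}^{m_j}e^{il/m_j},\quad|s_j|\ge\frac{m_j}2 .
\]
If $|c_j-\frac14|\ge\frac18$, the factor in parentheses has modulus at least $\frac18$ on $\mathcal A^-$. Otherwise $|c_j|\ge\frac18$, and the factor has modulus at least $\frac18-\frac1{64}$ on $\mathcal A^+$. In either case \eqref{E:lower} gives
\[
\lim_{r\to1}\int_{b\Omega}|\Pi_ju(rx)|\,d\omega(x)\gtrsim m_jN_j^{-11/16}\log N_j\gtrsim j .
\]
But $\omega$ is rotation invariant, so the left side is bounded by the constant in \eqref{E:means}, for every $j$. This contradiction proves the theorem. \qed

\section{Appendix: Proof of Proposition \ref{P:hyp}}

\subsection{Convex domains}
For small $\epsilon$, the domain $D_\epsilon$ is convex and lies between $B(0,2r_0)$ and $B(0,1/r_0)$. So it is enough to verify (H1)--(H3) for any convex domain $D$ between these balls. Its Lipschitz character is controlled by $r_0$, and it has a supporting half-space at each boundary point. This gives (H1). For (H2) take the straight segment, along which $\delta((1-t)z)\ge2r_0t$.

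For (H3), we first show that
\begin{equation}\label{E:midpoint}
g\big(\tfrac12(z+y)\big)\ge c\,g(z)\qquad\text{for all }z,y\in D,
\end{equation}
with $c=c(n,r_0)>0$. For fixed $y$, the left side is a positive superharmonic function of $z\in D$. If $z\in\overline{B_0}$, then $\delta(\frac12(z+y))\ge r_0/2$, so the left side is bounded below there by Harnack's inequality. The function $g$ is bounded, is harmonic outside $\overline{B_0}$, and vanishes on $bD$. So \eqref{E:midpoint} follows from the maximum principle.

By iteration, the points $z_k=2^{-k}z+(1-2^{-k})y$ satisfy $g(z_k)\ge c^kg(z)$. If $2^{-k-1}<t\le2^{-k}$, then $tz+(1-t)y$ is the midpoint of $z_k$ and another point of the segment $[y,z]$. Hence
\[
g(tz+(1-t)y)\ge C^{-1}t^{C}g(z),\qquad0<t\le1 .
\]
Given $z\ne w$ in $D$, let $\varrho=|z-w|_w$ and $y=w-(z-w)/(2\varrho)$, which lies in $D$. Then $w=tz+(1-t)y$ with $t=1/(1+2\varrho)$, and (H3) follows.

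\subsection{Domains of class $C^{1,1}$}
Near $bD$ the function $\delta$ is of class $C^{1,1}$, and its gradient is the inner unit normal $\mathbf n(x)$ at the nearest boundary point $x$. For small $\epsilon$, the $D_\epsilon$ are $C^{1,1}$ domains with interior and exterior tangent balls of a fixed radius, and the distance to $bD_\epsilon$ is $\delta-\epsilon$. This gives (H1).

The complex tangent hyperplane to $bD_\epsilon$ at $x+\epsilon\mathbf n(x)$ is the translate by $\epsilon\mathbf n(x)$ of the one to $bD$ at $x$. Its points are within $\epsilon$ of the complement of $D$, so it misses $D_\epsilon$. Thus $D_\epsilon$ is $\C$-linearly convex, and hence $\C$-convex. The usual barriers on the tangent balls give $g_\epsilon\approx\delta-\epsilon$, uniformly in $\epsilon$. So (H3) follows from \eqref{E:up}.

For (H2), note that the complex tangent hyperplane at $x\in bD$ misses $B(0,4r_0)$. The Hermitian product of $x$ and $\mathbf n(x)$ therefore has modulus at least $4r_0$. So there are $c,s_0>0$ such that, for every $z\in D$ close enough to $bD$, the line $\C z$ contains a unit vector $e$ with
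\[
\delta(z+se)\ge\delta(z)+cs,\qquad0\le s\le s_0 .
\]
This segment is the first edge of the path, and it ends in a fixed compact set $\mathcal K\subset D$. We enlarge $\mathcal K$ so that it also contains the points of $D$ that are not close to $bD$. For $y\in\mathcal K$, the connected open set $\{\lambda:\lambda y\in D\}$ contains a polygonal path from $1$ to $0$, and the same path serves for all points near $y$. By compactness, finitely many paths serve for all of $\mathcal K$, and the resulting curves stay in a fixed compact subset of $D$. This proves (H2) for $D_\epsilon$, uniformly in small $\epsilon$. \qed

\begin{thebibliography}{CDM}
\bibitem[AC]{AC} H. Ahn and H. R. Cho, \emph{Zero sets of holomorphic functions in the Nevanlinna type class on convex domains in $\C^2$}, Japan. J. Math. 28 (2002).
\bibitem[An]{An} M. Andersson, \emph{Solution formulas for the $\dee\deebar$-equation and weighted Nevanlinna classes in the polydisc}, Bull. Soc. Math. France 113 (1985).
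\bibitem[APS]{APS} M. Andersson, M. Passare and R. Sigurdsson, \emph{Complex Convexity and Analytic Functionals}, Birkh\"auser, 2004.
\bibitem[BL]{BL} D. Barrett and L. Lanzani, \emph{The spectrum of the Leray transform for convex Reinhardt domains in $\C^2$}, J. Funct. Anal. 257 (2009).
\bibitem[BP]{BP} B. Berndtsson and M. P\u aun, \emph{Bergman kernels and subadjunction}, arXiv:1002.4145.
\bibitem[Bl]{Bl} Z. B\l ocki, \emph{The Bergman metric and the pluricomplex Green function}, Trans. Amer. Math. Soc. 357 (2005).
\bibitem[BC]{BC} A. Bonami and Ph. Charpentier, \emph{Solutions de l'\'equation $\deebar$ et z\'eros de la classe de Nevanlinna dans certains domaines faiblement pseudo-convexes}, Ann. Inst. Fourier 32 (1982).
\bibitem[BCD]{BCD} J. Bruna, Ph. Charpentier and Y. Dupain, \emph{Zero varieties for the Nevanlinna class in convex domains of finite type in $\C^n$}, Ann. of Math. 147 (1998).
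\bibitem[BGS]{BGS} D. Burkholder, R. Gundy and M. Silverstein, \emph{A maximal function characterization of the class $H^p$}, Trans. Amer. Math. Soc. 157 (1971).
\bibitem[CNS]{CNS} D.-C. Chang, A. Nagel and E. M. Stein, \emph{Estimates for the $\deebar$-Neumann problem in pseudoconvex domains of finite type in $\C^2$}, Acta Math. 169 (1992).
\bibitem[Ch]{Ch} Ph. Charpentier, \emph{Caract\'erisations des z\'eros des fonctions de certaines classes de type Nevanlinna dans le bidisque}, Ann. Inst. Fourier 34 (1984).
\bibitem[CDM]{CDM} Ph. Charpentier, Y. Dupain and M. Mounkaila, \emph{Estimates for solutions of the $\deebar$-equation and application to the characterization of the zero varieties of the functions of the Nevanlinna class for lineally convex domains of finite type}, J. Geom. Anal. 24 (2014).
\bibitem[CMS]{CMS} R. Coifman, Y. Meyer and E. M. Stein, \emph{Some new function spaces and their applications to harmonic analysis}, J. Funct. Anal. 62 (1985).
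\bibitem[Cu]{Cu} A. Cumenge, \emph{Zero sets of functions in the Nevanlinna or the Nevanlinna-Djrbachian classes}, Pacific J. Math. 199 (2001).
\bibitem[De]{De} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\deebar$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).
\bibitem[DF]{DF} K. Diederich and J. E. Forn\ae ss, \emph{Pseudoconvex domains with real-analytic boundary}, Ann. of Math. 107 (1978).
\bibitem[DM]{DM} K. Diederich and E. Mazzilli, \emph{Zero varieties for the Nevanlinna class on all convex domains of finite type}, Nagoya Math. J. 163 (2001).
\bibitem[DoF]{DoF} H. Donnelly and C. Fefferman, \emph{$L^2$-cohomology and index theorem for the Bergman metric}, Ann. of Math. 118 (1983).
\bibitem[Du]{Du} Y.-H. Du, \emph{Failure of bounded $\deebar$-solvability on pseudoconvex domains of finite type}, arXiv:2611.03127.
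\bibitem[GT]{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.
\bibitem[He]{He} G. M. Henkin, \emph{Solutions with estimates of the H. Lewy and Poincar\'e-Lelong equations. Construction of functions of the Nevanlinna class with prescribed zeros in a strictly pseudoconvex domain}, Dokl. Akad. Nauk SSSR 224 (1975).
\bibitem[Her]{Her} G. Herbort, \emph{Logarithmic growth of the Bergman kernel for weakly pseudoconvex domains in $\C^3$ of finite type}, Manuscripta Math. 45 (1983).
\bibitem[Ho-1]{Ho-1} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\deebar$ operator}, Acta Math. 113 (1965).
\bibitem[Ho-2]{Ho-2} L. H\"ormander, \emph{Notions of Convexity}, Birkh\"auser, 1994.
\bibitem[LS-1]{LS-1} L. Lanzani and E. M. Stein, \emph{The Cauchy integral in $\C^n$ for domains with minimal smoothness}, Adv. Math. 264 (2014).
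\bibitem[LS-2]{LS-2} L. Lanzani and E. M. Stein, \emph{On regularity and irregularity of certain holomorphic singular integral operators}, arXiv:1901.03402.
\bibitem[Ma]{Ma} P. Malliavin, \emph{Fonctions de Green d'un ouvert strictement pseudoconvexe et in\'egalit\'es de Nevanlinna}, C. R. Acad. Sci. Paris 278 (1974).
\bibitem[Mc]{Mc} J. McNeal, \emph{Estimates on the Bergman kernels of convex domains}, Adv. Math. 109 (1994).
\bibitem[NPZ]{NPZ} N. Nikolov, P. Pflug and W. Zwonek, \emph{Estimates for invariant metrics on $\C$-convex domains}, Trans. Amer. Math. Soc. 363 (2011).
\bibitem[RY]{RY} D. Revuz and M. Yor, \emph{Continuous Martingales and Brownian Motion}, 3rd ed., Springer, 1999.
\bibitem[Sk]{Sk} H. Skoda, \emph{Valeurs au bord pour les solutions de l'op\'erateur $d''$, et caract\'erisation des z\'eros des fonctions de la classe de Nevanlinna}, Bull. Soc. Math. France 104 (1976).
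\bibitem[X]{X} X. Xing, \emph{The $H^p$-corona theorem on bounded pseudoconvex domains with $C^2$ boundary}, arXiv:2611.30323.
\end{thebibliography}

\end{document}
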